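\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\DT}{DT}
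\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ind}{ind}

\title{Quantum periods and refined curve counts for toric CY3s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the quantum periods of the mirror curve of any smooth semi-projective toric Calabi-Yau 3-fold compute the Nekrasov-Shatashvili limit of its refined Donaldson-Thomas partition function, as conjectured by Aganagic, Cheng, Dijkgraaf, Krefl and Vafa. The identity is exact in the quantization parameter, and holds for mirror curves of every genus.
\end{abstract}

\maketitle

\section{Introduction}

The count of curves in a toric Calabi-Yau 3-fold has a refinement depending on two parameters $q,t$ \cite{IKV,NO}, and the mirror curve is expected to govern two of its specializations. At $t=q$ one recovers Gromov-Witten theory, which is computed by topological recursion on the curve \cite{BKMP,EO,FLZ}. At $t=1$ the logarithm of the partition function should have a simple pole, whose residue is the Nekrasov-Shatashvili free energy $F$ \cite{NS}. Extending a proposal of Mironov and Morozov \cite{MM}, Aganagic, Cheng, Dijkgraaf, Krefl and Vafa \cite{ACDKV} conjectured that $F$ is obtained by quantizing the curve. The monodromies of a solution of the resulting $q$-difference equation, or `quantum periods', should give the K\"ahler parameters along $A$-cycles and the derivatives of $F$ along $B$-cycles.

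The conjecture has been tested to finite order in many examples \cite{ACDKV,HKRS,CGM}, and it underlies the conjectural formulas for spectra of mirror curves \cite{GHM,WZH}. For geometries which engineer gauge theories, there are physical derivations of the difference equation from the instanton sum \cite{Pog,NPS,BIJ}. The mathematical results known to us concern mirror curves of genus one. There, the quantum $A$-period has been identified with a count of logarithmic curves \cite{GRZZ}, and a solution of the difference equation has been built from topological recursion and related to relative Gromov-Witten theory \cite{GZ,FGZ}.

Our starting point is the method by which Hu and Shende \cite{HS} solve the quantum mirror curve of a `strip', a toric Calabi-Yau 3-fold without compact surfaces: they conjugate it to a two-term operator by a product of dilogarithms. When compact surfaces are present, such a conjugation still exists near each point of the toric graph. The local conjugations disagree by scalars, and the product of these scalars around a face of the graph is a quantum $B$-period. In this form the periods are independent of coordinates, and their change under a flop is a calculation on the conifold. After enlarging the geometry and flopping, the whole operator becomes a product of strip operators, whose monodromy we can compute.

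Here we prove the conjecture for all smooth semi-projective toric Calabi-Yau 3-folds $X$. Theorem \ref{main} states that for every compact toric divisor $D_m$,
\[
\log B_m=\lim_{t\to1}\ \log t\cdot\partial_m\log Z_X,\qquad \partial_mQ^\beta=(D_m\cdot\beta)\,Q^\beta ,
\]
where $Z_X$ is the refined partition function of Nekrasov and Okounkov, and $Q^\beta$ and $B_m$ are the exponentiated quantum $A$- and $B$-periods. We do not assume that $X$ engineers a gauge theory, or that the refined topological vertex applies to it. The periods are constructed in Definition \ref{periods} and compared with WKB integrals in Proposition \ref{wkb}. We show in Propositions \ref{B flop} and \ref{A flop} that the two sides change in the same way under flops. Finally, Theorem \ref{honeycomb} treats the geometries to which all others are thereby reduced.

\setcounter{tocdepth}{2}
\tableofcontents

\section{Quantum periods by conjugation}

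\subsection{The quantum torus}

We write $\Bbbk=\Q(q^{1/2})$ and $\{w\}=w^{1/2}-w^{-1/2}$. Let $yx=qxy$ and $z^{(i,j)}=q^{ij/2}x^iy^j$. The action of $SL_2(\Z)$ on exponents is by algebra automorphisms. Fix a convex lattice polygon $\Delta$; we identify polygons with their sets of lattice points. The \emph{quantum mirror curve} is
\[
H=\sum_{m\in\Delta}c_mz^m ,
\]
where the $c_m$ are central variables.

A \emph{norm} is a choice of positive reals $|c_m|,|x|,|y|$, extended multiplicatively to Laurent monomials. A formal $\Bbbk$-linear combination of monomials is \emph{small} if it is supported in a semigroup generated by finitely many monomials of norm $<1$. It is then also small for all nearby norms. Let $\bA$ be the ring generated by monomials and small series. Its elements not involving $x,y$ are \emph{scalars}. We write $f\sim g$ if $f=g\cdot(1+\text{small})$. To \emph{change coordinates} will mean to apply $SL_2(\Z)$, to rescale $x$ and $y$ by scalars, and to multiply $H$ on the left by a monomial.

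Fix the $|c_m|$. At each point $(\log|x|,\log|y|)$ of the plane, the $m$ which maximize $|c_mz^m|$ form the \emph{dominant cell} $\tau$. These cells subdivide $\Delta$, and the locus where $\tau$ is not a single point is the dual graph $\Gamma$. We consider only norms for which each two-dimensional cell is a triangle of area $1/2$ or a parallelogram of area $1$.

\subsection{Dilogarithms and normal forms}

The quantum dilogarithm is
\[
\Psi(\xi)=\exp\Big(-\sum_{n\ge1}\frac{\xi^n}{n\{q^n\}}\Big),\qquad \Psi(q\xi)=(1-q^{1/2}\xi)\Psi(\xi).
\]
We use the solution of the strip in \cite{HS} in its rank one form: if $g=\prod_j\Psi(\beta_jx)/\prod_i\Psi(\alpha_ix)$, then
\begin{equation}\label{strip}
\Big(\prod_j(1-q^{1/2}\beta_jx)-\prod_i(1-q^{1/2}\alpha_ix)\,y\Big)\,g=\prod_j(1-q^{1/2}\beta_jx)\;g\cdot(1-y).
\end{equation}
Locally on $\Gamma$, every quantum mirror curve reduces to one of these.

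\begin{lemma}\label{normal form}
At a point of $\Gamma$ with dominant cell $\tau$, there exist $g,\tilde g\sim1$ and scalars $a_m\sim c_m$ such that
\[
Hg=\tilde gH_\tau,\qquad H_\tau=\sum_{m\in\tau}a_mz^m .
\]
\end{lemma}

\begin{proof}
Change coordinates so that $H=H_0+E$, where $H_0$ is $1+x$, or $1+x+y$, or $1+x+y+\zeta_0xy$, and $E=\sum_{j\ge1}\zeta_jz^{m_j}$. The $\zeta_j$ are scalar monomials, the terms of $H_0$ have norm $1$, and those of $E$ have norm $<1$. Write $\tau=\{\ell_i\ge0\}$ using the standard inequalities, and put $\delta(m)=\sum_i\max(0,-\ell_i(m))$.

We claim that for $m\notin\tau$ there is $w\in m-\tau$ such that some combination of $z^wH_0$ and $H_0z^w$ equals $z^m$ plus terms with smaller $\delta$. For the segment, take $w=m$ if $m$ is off the horizontal axis, and otherwise perform one step of division by $1+x$. In the other cases pick $i$ with $\ell_i(m)<0$. For the square, let $m-w$ be the vertex nearest to $m$. For the triangle, pick $j$ with $\ell_j(m)>0$ and let $m-w$ be the vertex where $\ell_j=1$. Then $m$ is an endpoint of the side $w+\{\ell_i=0\}$ of $w+\tau$. The ratios of the coefficients at the two ends of this side, in $z^wH_0$ and in $H_0z^w$, differ by the factor $q^{\pm\ell_i(m)}\ne1$. So we can eliminate the other endpoint. The vertices of $w+\tau$ off this side have smaller $\delta$, which proves the claim.

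Now expand $g$, $\tilde g$ and $H_\tau=H_0+\sum_{d\ge1}f_d$ by degree in $\zeta_1,\zeta_2,\dots$, with $g_0=\tilde g_0=1$. We must solve
\[
\tilde g_dH_0-H_0g_d+f_d=Eg_{d-1}-\sum_{0<i<d}\tilde g_if_{d-i}
\]
with $f_d$ supported on $\tau$, and we do so by iterating the claim.

It remains to check smallness. Each step preserves norms, so the norms in degree $d$ decay exponentially in $d$. Call $|k|+\delta(m)$ the size of $\zeta_0^kz^m$. A step does not increase size, and its multipliers exceed that size by a bounded amount. Size is subadditive up to a constant. By induction, the sizes in degree $d$ are at most $C(2d-1)$ for some $C$. Thus the exponents lie in a closed cone whose nonzero elements have norm $<1$. Enlarge it slightly to a rational polyhedral cone and apply Gordan's lemma.
\end{proof}

\subsection{Wavefunctions}

Let $e$ be an edge of $\Gamma$ with dominant cell $\{m,m'\}$. Given scalars $a_m\sim c_m$ and $a_{m'}\sim c_{m'}$, consider the module
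\[
V_e=\bA/\bA(a_mz^m+a_{m'}z^{m'}),
\]
with generator $1_e$. In coordinates where the binomial is $1-y$, it consists of series in $x$. In coordinates where the binomial is $1-x$, it consists of functions on $q^\Z$, and $1_e$ is the delta function at $1$. In both cases $(y\psi)(x)=\psi(qx)$. A \emph{wavefunction} on $e$ is a solution of $H\psi=0$ of the form $g1_e$ with $g\sim1$.

\begin{lemma}\label{edge}
A wavefunction on $e$ exists for exactly one value of $a_m/a_{m'}$, and is unique up to a scalar.
\end{lemma}

\begin{proof}
Lemma \ref{normal form} provides one, $g1_e$. Let $g'1'_e$ be another, for a possibly different ratio, and choose coordinates in which $1-y$ kills $1_e'$. Then $f=g^{-1}g'1_e'$ is a series in $x$ with $f\sim1$, and it is killed by $H_\tau$. That is, $f(x)=rf(qx)$, where $r$ is the quotient of the two ratios. The constant term gives $r=1$, and then the other terms vanish.
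\end{proof}

Since smallness is an open condition, the ratio and the wavefunction, as formal series, do not change when we move along $e$ or vary the norm while keeping the edge.

Now let $\tau$ be a two-dimensional cell and $e$ an edge at the corresponding vertex. In suitable coordinates, $H_\tau$ is the operator in \eqref{strip} with at most one $\alpha$ and one $\beta$, and $1-y$ is dominant on $e$. So $H_\tau$ kills a unique element $\Psi_{\tau,e}\in V_e$ which is $1_e$ plus terms of positive degree in $x$, namely a ratio of dilogarithms. This normalization is intrinsic, since the grading of $V_e$ is its decomposition into eigenspaces of $z^{m'-m}$.

If $g$ is as in Lemma \ref{normal form} at the vertex, then $g\Psi_{\tau,e}$ is a wavefunction on $e$. In particular, the ratios of Lemma \ref{edge} around $\tau$ are the ratios of the coefficients of $H_\tau$. Since $\Delta$ is simply connected, there are scalars $a_m\sim c_m$, unique up to a common factor, which give the ratios on all edges. We call them the \emph{flat coordinates}. If we normalize one $a_m$ to equal $c_m$, then $c\mapsto a$ is an invertible change of variables.

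\begin{definition}\label{periods}
Suppose the subdivision is a triangulation. Let $\bL\subset\Z^\Delta$ be defined by $\sum\beta_m=0$ and $\sum\beta_mm=0$. The \emph{quantum $A$-periods} are
\[
Q^\beta=\prod_ma_m^{\beta_m},\qquad\beta\in\bL .
\]
The \emph{transport} through a vertex, from $e$ to $e'$, is the scalar-linear map $g\Psi_{\tau,e}\mapsto g\Psi_{\tau,e'}$. For an interior point $m\in\Delta$, the \emph{quantum $B$-period} $B_m\sim1$ is the scalar by which a wavefunction is multiplied under transport counterclockwise around the face of $\Gamma$ dual to $m$.
\end{definition}

By homogeneity, $B_m$ is a series in the $Q^\beta$. We check that it does not depend on the choices of $g$, and at the same time give a way to compute it.

Choose coordinates in which a given trivalent vertex lies at $|x|=|y|=1$, and $H_\tau\psi=0$ reads $\psi(x)=\Lambda_0(x)\psi(qx)$, with
\begin{equation}\label{two cases}
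\Lambda_0=1-\frac1{qx}\qquad\text{or}\qquad\Lambda_0=\frac1{1-x}.
\end{equation}
There are then a left edge, a right edge, and a vertical edge with binomial $1-x$. The latter points up in the first case and down in the second. Let $\cM$ be the ring defined like the scalars, but with coefficients in $\Bbbk(x)$. Then $\bA$ acts on the free module $\cM\psi_0$ by $y(f\psi_0)=f(qx)\Lambda_0^{-1}\psi_0$.

\begin{lemma}\label{vertex}
Write $g\psi_0=f\psi_0$.
\begin{enumerate}
\item The solutions of $H\psi=0$ in $\cM\psi_0$ are the scalar multiples of $f\psi_0$.
\item On the left and right edges, $g\Psi_{\tau,e}$ is $\Psi_{\tau,e}$ times the expansion of $f$ at $x=0$ and at $x=\infty$, respectively.
\item On the vertical edge, for $k\ge0$,
\[
(g\Psi_{\tau,e})(q^k)=\lim_{x\to1}f(q^kx)\prod_{j=0}^{k-1}\Lambda_0(q^jx)^{-1}.
\]
In the first case of \eqref{two cases}, the coefficients of $f$ are regular at $1,q,q^2,\dots$.
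\end{enumerate}
In particular, transport is independent of $g$.
\end{lemma}

\begin{proof}
If $H\psi=0$, then $g^{-1}\psi=r\psi_0$ is killed by $H_\tau$. So $r(qx)=r(x)$, and $r$ is a scalar. Statements (2) and (3) hold for every $g\in\bA$. Indeed, they are linear in $g$, and for $g=x^iy^j$ they follow by iterating the first order equation satisfied by both $\psi_0$ and $\Psi_{\tau,e}$.
\end{proof}

\subsection{Comparison with WKB integrals}

In \cite{ACDKV}, the periods are integrals of $d\log\psi$. We explain why ours are the same; this is not used later. Put $q=e^\hbar$, and choose coordinates in which no edge of $\Gamma$ is vertical. For complex $c_m$, the WKB solution of $H\psi=0$ defines
\[
\lambda=d\log\psi=\hbar^{-1}\log y\,d\log x+\sum_{j\ge0}\hbar^j\lambda_j ,
\]
where the $\lambda_j$ are rational forms on the classical curve, regular away from punctures and branch points of $x$. Near the large radius limit, the curve consists of a pair of pants for each vertex of $\Gamma$ and a long neck for each edge.

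\begin{proposition}\label{wkb}
Order by order in $\hbar$, the form $\lambda$ differs on each neck by an exact form from the WKB form of $a_mz^m+a_{m'}z^{m'}$. If $\gamma$ is a cycle running counterclockwise around the face $m$, along which $\log x$ and $\log y$ are single valued, then $\oint_\gamma\lambda-\log B_m$ is a polynomial of degree at most two in the logarithms of the flat coordinates.
\end{proposition}

\begin{proof}
On a neck, each coefficient of $\lambda$ is that of the dominant binomial plus a convergent power series in the subdominant terms. Absorb the $x$-independent part of this series into the ratio of the coefficients of the binomial, and integrate the rest. This gives $\psi=\phi_e1_e$, where $1_e$ is the Gaussian solution of the new binomial and $\log\phi_e$ is a Laurent series in a root of $x$. Expanded in the subdominant terms, $\psi$ is a wavefunction over $\C((\hbar))$. Lemma \ref{edge} now gives the first assertion.

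On a pair of pants, let $\psi_\tau$ be the WKB solution of $H_\tau$, and expand $\psi/\psi_\tau$ in the $\zeta_j$. Then $g^{-1}\psi$ is killed by $H_\tau$, so it is a constant multiple of $\psi_\tau$. Thus $\lambda=d\log(g\psi_\tau)$. Near each puncture, $\psi_\tau$ is a constant multiple of $\Psi_{\tau,e}$. So the integral of $\lambda$ across the pair of pants, from $e$ to $e'$, is
\[
\log(g\Psi_{\tau,e'})-\log(g\Psi_{\tau,e})+k_\tau ,
\]
evaluated at the endpoints, where $k_\tau$ depends only on $H_\tau$ and the class of the path. Rescaling $x,y$ removes all parameters from $H_\tau$, and $\log1_e$ is quadratic in $\log x$ and $\log a$. Hence $k_\tau$ has degree at most two in $\log a$. Adding the integrals along the necks gives $\log B_m+\sum k_\tau$.
\end{proof}

\section{Recollections on refined Donaldson-Thomas theory}

\subsection{The partition function}

The cone over a triangulation as above is the fan of a smooth semi-projective toric Calabi-Yau 3-fold $X$, and every such 3-fold with a torus fixed point arises this way. The toric divisor $D_m$ is compact exactly when $m$ is interior. We identify $H_2(X,\Z)=\bL$ by $\beta_m=D_m\cdot\beta$.

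Let $\bT$ be the torus of $X$, and $\bT_0\subset\bT$ the subtorus preserving the volume form. Fix a \emph{slope}, meaning an injective homomorphism from the characters of $\bT_0$ to $\mathbb R$. For a virtual representation $V$ of $\bT_0$, let $\sgn V$ be the number of its positive weights minus the number of its negative weights. For an equivariant complex $E$ with proper support, put
\[
\ind E=\tfrac12\sgn\big(\chi(\cO_X,E)+\chi(E,\cO_X)-\chi(E,E)\big).
\]
The limit along the slope of the $K$-theoretic Donaldson-Thomas series is \cite{NO,Arb}
\begin{equation}\label{DT}
\DT(X)=\sum_\Sigma(-\kappa^{1/2})^{\ind\cO_\Sigma}\,(-p)^{\chi(\cO_\Sigma)}\,Q^{[\Sigma]},
\end{equation}
where $\Sigma$ runs over the $\bT$-invariant proper subschemes of dimension at most one. The \emph{refined partition function} $Z_X$ is $\DT(X)$ divided by its $Q^0$ term. We set $p=q^{1/2}t^{1/2}$ and $\kappa^{1/2}=q^{1/2}t^{-1/2}$. For example, the resolved conifold gives
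\[
Z_{\mathrm{con}}(Q)=\prod_{i,j\ge1}(1-Qq^{i-1/2}t^{j-1/2})=\exp\Big(-\sum_{n\ge1}\frac{Q^n}{n\{q^n\}\{t^n\}}\Big).
\]
We write $\partial_mQ^\beta=(D_m\cdot\beta)Q^\beta$, so that $\partial_m=a_m\partial_{a_m}$.

\subsection{The Nekrasov-Shatashvili limit}

\begin{theorem}\label{main}
Let $X$ be a smooth semi-projective toric Calabi-Yau 3-fold and $D_m$ a compact toric divisor. For any slope, the coefficient of each $Q^\beta$ in $\partial_m\log Z_X$ is a rational function of $q^{1/2},t^{1/2}$ with at most a simple pole at $t^{1/2}=1$. When the $Q^\beta$ are identified with the quantum $A$-periods,
\begin{equation}\label{main eq}
\lim_{t^{1/2}\to1}\ \log t\cdot\partial_m\log Z_X=\log B_m .
\end{equation}
\end{theorem}

The theorem follows from Proposition \ref{reduction} and Theorem \ref{honeycomb} below.

\begin{example}
For local $\bP^2$, take $H=1+x+y+\zeta z^{(-1,-1)}$. At the vertex $|x|=|y|=1$ one finds $H_\tau=a_0+x+y$ and, to first order in $\zeta$,
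\[
a_0=1+(q^{1/2}+q^{-1/2})\zeta,\qquad f=1+\frac{\zeta}{q-1}\Big(\frac{q^{3/2}}x+\frac{q^{-1/2}}{1+x/q}\Big).
\]
On the left edge $\Psi_{\tau,e}=1+x/(q-1)+\cdots$. Dividing the constant term of $f\Psi_{\tau,e}$ by $f(-1)$, and using the threefold symmetry, we get $\log B_0=3(q+1+q^{-1})Q/\{q\}+O(Q^2)$. On the other side, lines contribute $-(\kappa+1+\kappa^{-1})Q/(\{q\}\{t\})$ to $\log Z_X$, and they have intersection number $-3$ with $D_0$.
\end{example}

\begin{remark}
Equation \eqref{main eq} is an identity of formal series in $Q$, and we make no assertion about convergence. As usual, $Z_X$ omits the classical terms of the free energy; these correspond to the polynomial in Proposition \ref{wkb}, which we do not evaluate.
\end{remark}

\section{Flops}

Consider a norm whose subdivision contains exactly one parallelogram $\tau$; we call it the \emph{wall norm}. Nearby norms give two triangulations, hence 3-folds $X$ and $X^+$ related by the flop of a $(-1,-1)$-curve $C\subset X$. The flopped curve has class $-C\in\bL$.

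\subsection{Periods}

\begin{proposition}\label{B flop}
The flat coordinates for $X$ and $X^+$ agree, and
\[
B_m(X)\,\Psi(Q^C)^{-D_m\cdot C}=B_m(X^+)\,\Psi(Q^{-C})^{D_m\cdot C}.
\]
Both sides are $\sim1$ for the wall norm.
\end{proposition}

\begin{proof}
At the wall norm we have flat coordinates, and after choosing $g$ at each vertex we have a monodromy $B_m^0$, defined as before. All these data remain valid at nearby norms, which proves the first assertion. At the two new vertices of $X$, we obtain normal forms for $H$ by composing the normal form at $\tau$ with normal forms for $H_\tau$. So it suffices to show that, for the operator $H_\tau$, counterclockwise transport along the face $m\in\tau$ sends $\Psi_{\tau,e}$ to $\Psi(Q^C)^{D_m\cdot C}\Psi_{\tau,e'}$. Then both sides of the formula equal $B_m^0$.

Put $Q=Q^C$. In suitable coordinates,
\[
H_\tau=(1-q^{1/2}Qx)-(1-qx)y,
\]
and $C$ is dual to the diagonal from $(0,0)$ to $(1,1)$. At the left vertex we may take $g=\Psi(Qx)$, and at the right vertex $g=\Psi(q^{-1/2}/x)$. Both give the wavefunction $\Psi(Qx)\Psi(q^{-1/2}/x)1_e$ on the compact edge. Thus $\Psi_{\tau,\mathrm{left}}$ is transported to $\Psi_{\tau,\mathrm{right}}$. The upward leg leaves the left vertex, and its generator is the delta function at $x=1$, where $g=\Psi(Q)$. Thus $\Psi_{\tau,\mathrm{left}}$ is transported to $\Psi(Q)\Psi_{\tau,\mathrm{up}}$.

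The faces $(0,1)$ and $(1,1)$ therefore receive the factors $\Psi(Q)$ and $\Psi(Q)^{-1}$, as required. The other two faces follow by a half turn.
\end{proof}

\subsection{Sheaves}

The unrefined form of the next result is known \cite{KM,Tod,Cal}, as is a version for the refined topological vertex \cite{Tak2}. We need it for \eqref{DT} with arbitrary slope. We cross the walls of Nagao and Nakajima \cite{NN}, keeping track of the index.

\begin{proposition}\label{A flop}
We have $Z_X/Z_{\mathrm{con}}(Q^C)=Z_{X^+}/Z_{\mathrm{con}}(Q^{-C})$. Here the terms with fixed $\beta$ modulo $\Z C$ are Laurent series in $p$, whose coefficients are Laurent polynomials in $Q^C$ and $\kappa^{1/2}$.
\end{proposition}

We first recall some facts from \cite{Bri,VdB}. Let $\pi:X\to X_0$ contract $C$, and let $L=\cO(D_m)$ be a toric line bundle of degree one on $C$. Let $\cA_k$ be the category of complexes $E$ with cohomology in degrees $-1,0$, such that $H^{-1}(E)$ is an iterated extension of sheaves $\cO_C(j)$ with $j<k$, and $H^0(E)$ has no nonzero map to these. It is equivalent to the category of coherent modules over $\pi_*\mathcal{E}nd(L^k\oplus L^{k+1})$. Its simple objects are the points off $C$, together with $\cO_C(k)$ and $\cO_C(k-1)[1]$. It contains $\cO_X$ when $k\le0$.

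The algebras for $\cA_0(X)$ and $\cA_{-1}(X^+)$ coincide. The resulting derived equivalence is equivariant, linear over $X_0$, and matches $\cO$ and $\cO(D_m)$ on the two sides. So it preserves the index and the class $(\beta,\chi)$.

\begin{proof}[Proof of Proposition \ref{A flop}]
For $k\le0$, let $\Hilb_k$ be the set of $\bT$-invariant quotients $\cO_X\to E$ in $\cA_k$ with proper support of dimension at most one. Let $\DT_k$ be the sum \eqref{DT} over $\Hilb_k$. Then $\DT_0(X)=\DT_{-1}(X^+)$.

\emph{Weights.} If $P\in\cA_k$ is simple and $V\otimes P$ is an invariant subquotient of $\cO_X$, then the $\bT_0$-weights of $V$ are distinct. Indeed, $V$ is a subquotient of the space of sections of a line bundle over a toric chart of $X_0$. Each $\bT_0$-weight space of sections is a cyclic module over $\C[\varpi]$, where $\varpi$ is the monomial cutting out the toric boundary, and $\varpi$ kills $V$.

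\emph{Finiteness.} Fix $\beta$ modulo $\Z C$. There are finitely many possibilities for $E$ at the generic points of the curves other than $C$. These determine the quotient of $E$ by its maximal subobject of finite length. The simple objects have classes
\begin{equation}\label{simples}
(0,1),\qquad(C,k+1),\qquad(-C,-k),
\end{equation}
which lie in an open half plane. So the class of $E$ bounds the length of that subobject. By the statement about weights, $\Hilb_k$ is finite in each class.

\emph{Crossing one wall.} Let $k\le-1$, and put $P=\cO_C(k)$ and $n=-k-1$. We have
\[
\cA_k\cap\cA_{k+1}=\{E\in\cA_k:\Hom(E,P)=0\}=\{E\in\cA_{k+1}:\Hom(P[1],E)=0\}.
\]
Call an element $\cO_X\to E_0$ of $\Hilb_k\cap\Hilb_{k+1}$ a \emph{core}, and let $I_0$ be its kernel. Put
\[
A_-=\Hom(P,E_0)=\Ext^1(P,I_0),\qquad A_+=\Ext^1(I_0,P)^*=\Ext^2(P,I_0),
\]
as representations of $\bT_0$. Since $\Hom(P,I_0)=\Hom(I_0,P)=0$, we have $\chi(P,I_0)=A_+-A_-$. This has rank $-\chi(P)=n$.

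Recall that $\Ext^1(P,P)=0$. Given an element of $\Hilb_k$ with kernel $I$, the kernel $I_0$ of $I\to\Hom(I,P)^*\otimes P$ therefore defines a core. This identifies $\Hilb_k$ with the set of cores equipped with an invariant subspace $V\subset A_-$. Dually, dividing $E\in\Hilb_{k+1}$ by $\Hom(P[1],E)\otimes P[1]$ identifies $\Hilb_{k+1}$ with the set of cores equipped with an invariant quotient $V$ of $A_+$.

In both cases $[E]=[E_0]-V\cdot[P]$. By Serre duality, and since $\chi(P,P)=0$ as a character of $\bT_0$,
\[
\ind E=\ind E_0+\sum_{v\in V}\varphi(v),\qquad\varphi(v)=\sgn\big(v^{-1}(A_--A_+)\big),
\]
where $v$ runs over weights. The weights of $A_-$ are distinct, as are those of $A_+$. So the core contributes to $\DT_k$ and $\DT_{k+1}$ its own term times
\[
\prod_{v\in A_\mp}\big(1+Q^{-C}(-p)^n(-\kappa^{1/2})^{\varphi(v)}\big).
\]
Weights common to $A_-$ and $A_+$ give equal factors and do not affect $\varphi$, so discard them. As $v$ increases, $\varphi$ moves from $-n$ to $n$. It goes up by two at each weight of $A_+$ and down by two at each weight of $A_-$, taking the middle value at the weight itself. Hence its values on $A_+$ are its values on $A_-$ together with $-n+1,-n+3,\dots,n-1$. We conclude that
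\begin{equation}\label{one wall}
\DT_{k+1}=\DT_k\cdot\prod_{\substack{i,j\ge1\\ i+j=n+1}}(1-Q^{-C}q^{i-1/2}t^{j-1/2}).
\end{equation}

\emph{The limit.} As $\dim A_+\ge\dim A_-$, each class occurring in $\Hilb_k$ occurs in $\Hilb_{k+1}$; for $k=-1$ the converse holds too. Apply \eqref{simples} with $k=0$ and $k=-1$. For fixed $\beta$ modulo $\Z C$, we see that $\chi$ is bounded below, and that finitely many $\beta$ occur for each $\chi$, uniformly in $k$.

If $E\in\Hilb_k$, then also $H^0(E)\in\Hilb_k$, and $\chi(E)\ge\chi(H^0(E))-k$ unless $H^{-1}(E)=0$. So in a fixed class and for $k\ll0$, each $E$ is the structure sheaf of a subscheme. Conversely, each invariant subscheme lies in $\Hilb_k$ for $k\ll0$. Thus $\DT_k\to\DT(X)$, and \eqref{one wall} gives
\[
\DT_0(X)=\DT_{-1}(X)=\DT(X)\,Z_{\mathrm{con}}(Q^{-C}).
\]
The same holds for $X^+$, so $\DT(X)/Z_{\mathrm{con}}(Q^C)=\DT(X^+)/Z_{\mathrm{con}}(Q^{-C})$. Among the classes in $\Z C$, the left side involves only nonnegative multiples of $C$ and the right side only nonpositive ones. So the $Q^0$ terms of $\DT(X)$ and $\DT(X^+)$ agree, and we may divide by them.
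\end{proof}

\subsection{Reduction to honeycombs}

The \emph{honeycomb} of size $N$ is the 3-fold for $\Delta=[0,N]^2$, with each unit square cut by the diagonal parallel to $(1,1)$.

\begin{proposition}\label{reduction}
If Theorem \ref{main} holds for honeycombs, then it holds for all $X$.
\end{proposition}

\begin{proof}
We have $\log t\cdot Q\partial_Q\log Z_{\mathrm{con}}(Q)\to\log\Psi(Q)$. So by Propositions \ref{B flop} and \ref{A flop}, the theorem holds for $X$ if and only if it holds for $X^+$. The heights $h_m=-\log|c_m|$ for which every lattice point is a vertex of the subdivision form an open convex cone. A generic segment in this cone meets only triangulations and wall norms. Thus the theorem holds for all our triangulations of $[0,N]^2$.

Given any $X$, place $\Delta$ in such a square. Extend its heights convexly to the square, add a small multiple of $|m|^2$, and perturb generically. Then add $M\rho$, where $\rho$ is the distance to $\Delta$. For all large $M$ we get one and the same triangulation, which extends that of $\Delta$. Let $X'\supset X$ be its 3-fold. Give $c_m$ degree $\rho(m)$. Effective classes, and the scalar series which are small for all these norms, have nonnegative degree. We take the degree zero part of \eqref{main eq} for $X'$, with $m$ interior to $\Delta$.

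The normal forms at cells of $\Delta$ are power series in the $c_{m'}$ with $m'\notin\Delta$. Taking degree zero sets these to zero, and so gives the periods of $X$. On the other side, the curves dual to boundary segments of $\Delta$ have positive degree. So the degree zero part of $Z_{X'}$ is $Z_X$ times the contribution of curves dual to segments outside $\Delta$. These curves are disjoint from $D_m$, and $\partial_m$ kills their contribution.
\end{proof}

\section{Refined vertex calculations}

In this section $X$ is the honeycomb of size $N$. We start from variables $a_m$, with $Q^\beta=\prod a_m^{\beta_m}$, and use $Z_X$ to construct a quantum mirror curve having these flat coordinates. The passage from an instanton sum to Bethe equations and a factorized operator follows \cite{Pog,NPS}. That the ratio of two solutions should give a derivative of the free energy is familiar from the Toda chain \cite{KT}. We give proofs in the setting of formal series.

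\subsection{The refined vertex}

Let $e=(\alpha,i)$ be the vertical edge of $\Gamma$ dual to the segment from $(\alpha-1,i)$ to $(\alpha,i)$. We call $i$ its \emph{level}; the edge is compact if $0<i<N$. Its position, and its K\"ahler parameter when it is compact, are
\[
w_e=-\frac{a_{\alpha-1,i}}{a_{\alpha,i}},\qquad Q_e=\frac{a_{\alpha,i+1}\,a_{\alpha-1,i-1}}{a_{\alpha-1,i}\,a_{\alpha,i}}.
\]
The other edges form $N$ strips, the $i$-th lying between levels $i-1$ and $i$. Along it we have $|w_{\alpha,i}|<|w_{\alpha,i-1}|<|w_{\alpha+1,i}|$, and the successive ratios are its K\"ahler parameters. We choose the norm so that all $|w_e|$ are distinct, and write $e\prec f$ if $|w_e|<|w_f|$.

Assign a partition $\lambda_e$ to each vertical edge, empty if $e$ is noncompact. Put
\[
x_{e,k}=w_eq^{k-1}t^{-\lambda_{e,k}},\qquad S_e=(1-q)\sum_{k\ge1}x_{e,k},\qquad T_e=\frac{1-S_eS_e^*}{(1-q^{-1})(1-t)}.
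\]
The sum $S_e$ telescopes to a Laurent polynomial, and $*$ inverts all variables. Then $T_e$ is the tangent character of the Hilbert scheme of $\C^2$ at $\lambda_e$. We extend $\{\,\cdot\,\}$ multiplicatively to virtual characters, and write $\Exp$ for the plethystic exponential.

\begin{lemma}
After possibly rotating $\Delta$ by a half turn,
\begin{equation}\label{nekrasov}
Z_X=\sum_\lambda\prod_e\frac{Q_e^{|\lambda_e|}}{\{T_e\}}\prod_{e\prec f}\Exp\Big(\frac{C_{ef}\,S_eS_f^*}{\{q\}\{t\}}\Big).
\end{equation}
Here $C_{ef}$ is $-1$ if the levels of $e,f$ are adjacent, $\kappa^{1/2}+\kappa^{-1/2}$ if both equal some $0<i<N$, one of $\kappa^{\pm1/2}$ if both equal $0$ or $N$, and zero otherwise.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.5]{Arb}, $Z_X$ depends on the slope only through its signs on the noncompact directions of the Hilbert scheme of curves. Here these are the weights of the noncompact toric curves, which are horizontal or vertical. So we may assume the slope nearly vanishes on the vertical weight. For such slopes, $Z_X$ is given by the refined topological vertex of \cite{IKV}, with vertical preferred direction \cite[Section 8]{NO}, \cite[Section 4]{Arb}.

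All compact toric curves of $X$ are $(-1,-1)$-curves, so the framing factors cancel, and the rules are as follows. A vertical edge contributes $Q_e^{|\lambda_e|}/\{T_e\}$. Any other compact edge carries a partition $\mu$ and contributes $(-Q)^{|\mu|}$. An endpoint of $e$, with $\mu$ on its left and $\nu$ on its right, contributes
\[
\sum_\eta\kappa^{\pm|\eta|/2}\,s_{\mu^t/\eta}\Big[-\frac{w_eS_e^*}{\{t\}}\Big]\,s_{\nu/\eta}\Big[-\frac{S_e}{w_e\{q\}}\Big],
\]
with opposite signs at upper and lower endpoints. Depending on the slope, left and right may be exchanged; the half turn corrects this.

Now sum along each strip with the skew Cauchy identities \cite[I.5]{Mac}, as in \cite{Tak1,HoS}. Each pair of vertices of the strip gives a factor $\Exp(CS_eS_f^*/(\{q\}\{t\}))$. We have $C=-1$ if their vertical edges point in opposite directions, and $C=\kappa^{\pm1/2}$, according to the direction, if they point the same way. Multiplying over the strips gives \eqref{nekrasov}.
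\end{proof}

\subsection{Bethe equations}

We use a formal version of the saddle point method; compare \cite[Section 6]{KS}. Write $\theta_k=\xi_k\partial_{\xi_k}$, and let $1_k$ be the $k$-th basis vector.

\begin{lemma}\label{saddle}
Let $\cR$ be a $\Q$-algebra and $Z=\sum_{n\in\Z_{\ge0}^r}\mu(n)\xi^n\in\cR((\epsilon))[[\xi]]$. Suppose $\mu(0)=1$ and
\[
\{e^{\epsilon(n_k+1)}\}\,\mu(n+1_k)=\gamma_k(\epsilon n,\epsilon)\,\mu(n),\qquad\gamma_k\in\cR[[v_1,\dots,v_r,\epsilon]].
\]
Then $W=\epsilon\log Z$ is regular at $\epsilon=0$. Put $\bar v_k=\theta_kW|_{\epsilon=0}$. For $\phi\in\cR[[v,\epsilon]]$, the average
\[
\langle\phi\rangle=Z^{-1}\sum_n\phi(\epsilon n,\epsilon)\mu(n)\xi^n
\]
is regular at $\epsilon=0$, with value $\phi(\bar v,0)$. Moreover $\{e^{\bar v_k}\}=\xi_k\gamma_k(\bar v,0)$.
\end{lemma}

\begin{proof}
We have $\langle\phi\rangle=\phi(\epsilon\theta+\theta W,\epsilon)\cdot1$, and the hypothesis says $\langle\{e^{v_k}\}\rangle=\xi_k\langle\gamma_k\rangle$. Suppose $W$ is regular in degrees less than $|n|$, and take the coefficient of $\xi^n$ in this equation. The right side is regular. The left side is $\epsilon^{-1}\{e^{\epsilon n_k}\}W_n$ plus regular terms. Choosing $k$ with $n_k>0$ shows that $W_n$ is regular. The other claims follow by setting $\epsilon=0$.
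\end{proof}

We apply this to \eqref{nekrasov}, divided by its term with all $\lambda_e$ empty, with $t=e^\epsilon$. For now we regard the $Q_e$ as independent of the $w_e$. Let $n_{e,K}$ be the number of columns of length $K$ in $\lambda_e$. We introduce a variable $\xi_{e,K}$ to count them, and afterwards set it to $Q_e^K$; each order in the $Q_e$ involves finitely many of these variables.

Omit the index $e$, and put $S_{>K}=(1-q)\sum_{l>K}x_l$. Adding a column of length $K$ divides $x_1,\dots,x_K$ by $t$, and adds to $T_e$ the character
\[
\sum_{j\le K}\big(\kappa x_jS_{>K}^*+S_{>K}/x_j\big).
\]
Its only weight not involving $q$ is $\kappa x_K/x_{K+1}=t^{-n_K-1}$. The pair factors are multiplied by $\prod_{j\le K}\Exp(C_{ef}\kappa^{1/2}x_jS_f^*)$ for $f\succ e$, and by $\prod_{j\le K}\Exp(C_{ef}\kappa^{-1/2}S_f/x_j)$ for $f\prec e$. So the lemma applies. The logarithm of the term we divided by visibly has a simple pole, so
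\[
F=\lim_{\epsilon\to0}\epsilon\log Z_X
\]
exists.

From now on $x_{e,k}$ denotes the limit of the average of this quantity. Since $\bar v_{e,K}$ is $Q_e^K$ times a unit, $x_{e,k}/(w_eq^{k-1})-1$ is $Q_e^k$ times a unit. Define
\[
R_e(\xi)=\prod_{k\ge1}\frac{\xi-x_{e,k}}{\xi-w_eq^{k-1}},\qquad Y_e^\pm(\xi)=\big(1-(w_e/\xi)^{\pm1}\big)\frac{R_e(\xi)}{R_e(\xi/q)}.
\]
Then $Y_e^+(\infty)=Y_e^-(0)=1$ and $Y_e^-=-(\xi/w_e)Y_e^+$. Fix a compact $e$, and let $Y_f$ mean $Y_f^+$ if $f\prec e$ and $Y_f^-$ if $f\succ e$. Put
\[
\Phi(\xi)=Q_e\,\frac{\prod_{f\text{ on adjacent levels}}Y_f(q^{1/2}\xi)}{\prod_{f\ne e\text{ on the same level}}Y_f(\xi)Y_f(q\xi)}.
\]
The last assertion of Lemma \ref{saddle} becomes
\begin{equation}\label{column}
\prod_{j\le K}\Phi(x_j)=\prod_{j\le K}\{qx_jS_{>K}^*\}\{S_{>K}/x_j\}.
\end{equation}
On the right, each pair $j\le K<l$ contributes $\{qx_j/x_l\}/\{x_j/(qx_l)\}$. This expression is inverted by exchanging $j$ and $l$, and equals $-1$ when $j=l$. So the quotient of two consecutive equations \eqref{column} is the Bethe equation
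\begin{equation}\label{bethe}
\Phi(x_K)=\{q\xi S_e^*\}\{\xi S_e^*\}\big|_{\xi=x_K}=-q^{1/2}\,Y_e^+(q\xi)Y_e^-(\xi)\big|_{\xi=x_K}.
\end{equation}

We also need the derivatives of $F$. Put
\[
u_e=\exp(-Q_e\partial_{Q_e}F),\qquad b_e=\exp(-w_e\partial_{w_e}F),
\]
with $u_e=1$ for noncompact $e$. On the circle $|\xi|=|w_e|$, the series $\log(\Phi/Q_e)$ has no constant term in $\xi$. Let $G$ be the solution of $G(\xi)/G(q\xi)=\Phi(\xi)/Q_e$ whose logarithm also has none. Explicitly, $f\succ e$ contributes $\Exp(-C_{ef}\xi S_f^*/\{q\})$ to $G$, and $f\prec e$ contributes $\Exp(C_{ef}S_f/(\xi\{q\}))$, where $\kappa=q$ and the $x_{f,k}$ are treated as line elements. Differentiating \eqref{nekrasov} term by term and applying Lemma \ref{saddle}, we find
\begin{equation}\label{derivatives}
u_e=\prod_k\frac{x_k}{w_eq^{k-1}}=R_e(0),\qquad b_e=\prod_{s\in S_e}G(s)=\lim_{K\to\infty}G(w_eq^K)\prod_{j\le K}\frac{\Phi(x_j)}{Q_e}.
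\end{equation}

\subsection{A product of strip operators}

Now express $Q_e$ and $w_e$ in terms of the $a_m$, and put
\[
\mathsf Y_i(x)=a_{0,i}\prod_{\alpha=1}^NY^-_{\alpha,i}(x),\qquad\Lambda_i(x)=-\frac{\mathsf Y_i(q^{1-i/2}x)}{\mathsf Y_{i-1}(q^{(1-i)/2}x)},
\]
\begin{equation}\label{product}
H=\mathsf Y_0(x)\,(1-\Lambda_1y)(1-\Lambda_2y)\cdots(1-\Lambda_Ny).
\end{equation}
If we replace each $R_e$ by $1$, the $i$-th factor becomes the operator \eqref{strip} for the $i$-th strip, up to normalization.

For $|w_{\alpha,i}|<|x|<|w_{\alpha+1,i}|$, the series $\mathsf Y_i$ is $a_{\alpha,i}x^\alpha$ times the exponential of a small series with no constant term in $x$. We call $a_{\alpha,i}x^\alpha$ its \emph{monomial part}. Thus
\begin{equation}\label{partial product}
\mathsf Y_0(x)(-\Lambda_1y)\cdots(-\Lambda_iy)=\mathsf Y_i(q^{i/2}x)\,y^i
\end{equation}
has monomial part $a_{\alpha,i}z^{(\alpha,i)}$. In particular, the $i$-th strip is the locus $|\Lambda_iy|=1$, and $|\Lambda_1|>\cdots>|\Lambda_N|$.

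\begin{proposition}
The operator \eqref{product} equals $\sum_{m\in\Delta}c_mz^m$ for scalars $c_m\sim a_m$. Its flat coordinates are the $a_m$.
\end{proposition}

\begin{proof}
We first show that the expansion of $H$ does not change when $|x|$ crosses some $|w_e|$. This is clear for levels $0$ and $N$, where no denominator involving $e$ occurs. For $e$ of level $0<i<N$, only two factors involve $Y_e^\pm$. Their product is
\[
1-(\Lambda_i+\Lambda_{i+1})y+\Lambda_i(x)\Lambda_{i+1}(qx)y^2,
\]
and $\mathsf Y_i$ cancels from the last term. Put $\xi=q^{-i/2}x$, and rescale so that $w_e=1$. Comparing monomial parts gives
\begin{equation}\label{ratio}
\frac{\Lambda_{i+1}}{\Lambda_i}=\frac{\mathsf Y_{i+1}(q^{1/2}\xi)\,\mathsf Y_{i-1}(q^{1/2}\xi)}{\mathsf Y_i(\xi)\,\mathsf Y_i(q\xi)}=\frac{q^{-1/2}\,\Phi(\xi)}{Y_e^-(\xi)Y_e^+(q\xi)}.
\end{equation}
Regard $\Lambda_i+\Lambda_{i+1}$ as an element of $\cM$, in the variable $\xi$. Its coefficients can have poles only at $0$, $\infty$, and the points $q^{K-1}$ with $K\ge1$. The coefficients of $(\xi-x_K)(\Lambda_i+\Lambda_{i+1})$ are regular at $q^{K-1}$, so this series can be evaluated at $x_K$. It vanishes there by \eqref{bethe} and \eqref{ratio}. It is therefore divisible by $\xi-x_K$ among series with coefficients regular at $q^{K-1}$. So the coefficients of $\Lambda_i+\Lambda_{i+1}$ are Laurent polynomials in $\xi$, and its two expansions agree.

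For very small $|x|$, only nonnegative powers of $x$ occur in $H$. For very large $|x|$, only powers at most $N$ occur. So $H$ is supported on $\Delta$. In the face dual to $m$ we have $H\sim a_mz^m$ by \eqref{partial product}, whence $c_m\sim a_m$.

Let $h$ be an edge of the $i$-th strip, and form $V_h$ using the $a_m$. By \eqref{partial product}, $1_h$ is killed by $1-\Lambda_iy$ with $\Lambda_i$ replaced by its monomial part. So there is a unique $\phi_h\sim1$, whose logarithm has no constant term in $x$, with $(1-\Lambda_iy)\phi_h1_h=0$. On this strip $U_i=(1-\Lambda_{i+1}y)\cdots(1-\Lambda_Ny)\sim1$. Therefore
\begin{equation}\label{sh}
s_h=U_i^{-1}\phi_h1_h
\end{equation}
is a wavefunction. By Lemma \ref{edge}, the flat coordinates have the same ratio as the $a_m$ across $h$. The segments dual to such edges connect all of $\Delta$.
\end{proof}

Since $a\mapsto c$ is an invertible change of variables, \eqref{product} is the quantum mirror curve of $X$, written in its flat coordinates.

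\subsection{Transport between strips}

For a vertical edge $e$, let $s^-,s^+$ be the wavefunctions \eqref{sh} to the left and right of its lower endpoint. Let $\hat s^-,\hat s^+$ be those at its upper endpoint. We identify wavefunctions near $e$ by transport.

\begin{proposition}\label{transport}
Whenever the relevant endpoints exist,
\[
s^-=u_e\,s^+,\qquad\hat s^+=u_e\,\hat s^-,\qquad\hat s^+=u_eb_e\,s^+ .
\]
\end{proposition}

\begin{proof}
Suppose $e$ is compact, of level $i$. Use the coordinate $\xi$ with $w_e=1$, and omit the index $e$. On $|\xi|=1$, the series $\Lambda_i/Y^+(q\xi)$ is a monomial times $\gamma(\xi)/\gamma(q\xi)$, where $\log\gamma$ is small with no constant term. Absorb the monomial into $y$. The element $U_{i+1}^{-1}\gamma$ is $\sim1$ along the whole closed edge, so we may remove this common factor from all the wavefunctions. By \eqref{ratio}, we are left with the operator
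\[
\big(1-Y^+(q\xi)\,y\big)\Big(1-\frac{q^{-1/2}\Phi(\xi)}{Y^-(\xi)}\,y\Big).
\]
We apply Lemma \ref{vertex} at both ends.

At the upper endpoint $\Lambda_0=q^{-1/2}Q/(1-\xi)$, which is the second case of \eqref{two cases} up to rescaling $y$. The right factor kills $\hat f\psi_0$, where
\[
\hat f(\xi)=G(\xi)R(\xi/q).
\]
At the lower endpoint $\Lambda_0=1-1/(q\xi)$, and the left factor kills $R^{-1}\psi_0$. The solution $f\psi_0$ there is the preimage of $R^{-1}\psi_0$ under the right factor. That is,
\begin{equation}\label{f equation}
R(\xi)f(\xi)-\frac{q^{-1/2}\,\Phi(\xi)}{Y^-(\xi)Y^+(q\xi)}\,R(q\xi)f(q\xi)=1 .
\end{equation}
We have $R(\infty)=1$ and $R(0)=u$. By Lemma \ref{vertex}(2), $f$ gives the wavefunctions $s^+$ and $u^{-1}s^-$, while $\hat f$ gives $\hat s^+$ and $u\hat s^-$. This proves the first two formulas. For noncompact $e$, the same argument applies at the one endpoint, with $R=1$.

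Let $\psi$ and $\hat\psi$ be the wavefunctions on $e$ given by $f$ and $\hat f$. They are proportional, and we compute their ratio at $q^K$ for large $K$. Write $\approx$ for equality up to a factor $1+O(Q^K)$.

By Lemma \ref{vertex}(3), the coefficients of $f$ are regular at $1,q,q^2,\dots$. So we may put $\xi=x_K$ in \eqref{f equation}. Since $R(x_K)=0$, equation \eqref{bethe} gives $R(qx_K)f(qx_K)=1$. Since $f\sim1$, we have $f(q^K)\approx f(qx_K)$. Lemma \ref{vertex}(3) now gives
\begin{align*}
\psi(q^K)^{-1}&\approx R(qx_K)\prod_{j=1}^K(1-q^{-j}),\\
\hat\psi(q^K)&=G(q^K)\,\frac{q^{K/2}}{Q^K}\prod_{j=1}^{K-1}(1-q^j)\cdot\lim_{\eta\to1}(1-\eta)R(q^{K-1}\eta).
\end{align*}
Put $P(\xi)=\prod_{j<K}(1-x_j/\xi)$. From the definition of $R$,
\begin{align*}
R(qx_K)&\approx\frac{P(q^K)}{\prod_{j=2}^K(1-q^{-j})}\cdot\frac{1-x_{K+1}/(qx_K)}{1-q^{K-1}/x_K},\\
\lim_{\eta\to1}(1-\eta)R(q^{K-1}\eta)&\approx\frac{P(q^{K-1})}{\prod_{j=1}^{K-1}(1-q^{-j})}\cdot\big(1-q^{K-1}/x_K\big).
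\end{align*}
Multiplying, we get $\hat\psi/\psi\approx G(q^K)\,Q^{-K}\,\Pi$, where
\[
\Pi=(-1)^{K-1}q^{K^2/2}(1-q^{-1})\Big(1-\frac{x_{K+1}}{qx_K}\Big)P(q^K)P(q^{K-1}).
\]
On the other hand, in \eqref{column} we may replace $S_{>K}$ by $q^K$, except in the one factor $\{qx_K/x_{K+1}\}$ which is not a unit. As $\prod_{j<K}x_j\approx u\,q^{(K-1)(K-2)/2}$, this gives
\[
\prod_{j\le K}\Phi(x_j)\approx\{qx_K/x_{K+1}\}\{q\}\prod_{j<K}\{x_j/q^{K-1}\}\{q^K/x_j\}\approx u^{-1}\Pi .
\]
Thus $\hat\psi/\psi\approx u\,G(q^K)\prod_{j\le K}(\Phi(x_j)/Q)$. Let $K\to\infty$ and use \eqref{derivatives}.
\end{proof}

\begin{theorem}\label{honeycomb}
Theorem \ref{main} holds for honeycombs.
\end{theorem}

\begin{proof}
Rationality follows from \eqref{nekrasov}, and we have seen that $F$ exists. The face dual to an interior point $m=(\alpha,i)$ is a hexagon. Its left and right sides are $e=(\alpha,i)$ and $e'=(\alpha+1,i)$. Its bottom vertex is the upper endpoint of $f=(\alpha,i-1)$, and its top vertex is the lower endpoint of $f'=(\alpha+1,i+1)$.

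Start on the lower left side and go counterclockwise. By Proposition \ref{transport}, the wavefunctions \eqref{sh} acquire the factor $u_f^{-1}$ at the bottom, $u_{e'}b_{e'}^{-1}$ along $e'$, $u_{f'}^{-1}$ at the top, and $u_eb_e$ along $e$. Hence
\[
\log B_m=\big(Q_f\partial_{Q_f}+Q_{f'}\partial_{Q_{f'}}-Q_e\partial_{Q_e}-Q_{e'}\partial_{Q_{e'}}+w_{e'}\partial_{w_{e'}}-w_e\partial_{w_e}\big)F ,
\]
where the terms for noncompact $f,f'$ are omitted. By the formulas for $w_e$ and $Q_e$, the operator on the right is $a_m\partial_{a_m}=\partial_m$.
\end{proof}

\end{document}
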